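\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Xc}{X_{\mathrm{can}}}
\newcommand{\dke}{d_{\mathrm{KE}}}
\newcommand{\dgh}{d_{\mathrm{GH}}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The rate of convergence of the K\"ahler-Ricci flow]{The rate of geometric convergence of the K\"ahler-Ricci flow on minimal models of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a smooth minimal model of general type, of any dimension and from any initial K\"ahler metric, the normalized K\"ahler-Ricci flow is within Gromov-Hausdorff distance $C(1+t)^{3/2}e^{-t/2}$ of the K\"ahler-Einstein canonical model. The exponent $1/2$ is optimal. On surfaces containing a $(-2)$-curve the distance is comparable to $e^{-t/2}$, the Ricci curvature is uniformly bounded, and the full curvature is asymptotic to a constant times $e^t$. The singularity models are Kronheimer's ALE spaces, with periods given by the initial K\"ahler class.
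\end{abstract}

\maketitle

\section{Introduction}

The analytic minimal model program of Song and Tian \cite{ST1} predicts that the K\"ahler-Ricci flow first takes a projective manifold of nonnegative Kodaira dimension to a minimal model, and then converges as a metric space to the canonical model. For manifolds of general type the second step is now a theorem. This paper is about the speed of that convergence.

Let $X$ be a smooth minimal model of general type, that is, a projective manifold of dimension $n\ge2$ with $K_X$ nef and big. For suitable large $m$, the sections of $K_X^m$ define a birational morphism $\Phi:X\to\Xc\subset\mathbb P^N$ onto the canonical model. Let $D$ be its exceptional locus. For any K\"ahler metric $\omega_0$, the normalized K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega)-\omega,\qquad \omega|_{t=0}=\omega_0,
\end{equation}
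exists for all time and converges smoothly on compact subsets of $X\setminus D$ to a K\"ahler-Einstein metric \cite{Ts,TZo}. The metric completion of the limit is homeomorphic to $\Xc$ \cite{So}, and we denote it by $(\Xc,\dke)$. If $n=2$, it is a K\"ahler-Einstein orbifold \cite{Ko}.

Guo, Song and Weinkove \cite{GSW} proved that the flow converges to $(\Xc,\dke)$ in the Gromov-Hausdorff sense when $n=2$, extending the case of disjoint $(-2)$-curves in \cite{SW2}. Tian and Z.L. Zhang \cite{TZl} treated $n\le3$, Guo \cite{G} treated flows with a Ricci lower bound, and Wang \cite{Wa} treated all minimal models of general type. Lee, Tosatti and J. Zhang \cite{LTZ} recently proved Gromov-Hausdorff convergence whenever $K_X$ is semiample. These results are qualitative.

The most precise information known to us is due to Lott \cite{Lo}; see also the non-K\"ahler constructions in \cite{DO}. On surfaces whose $(-2)$-curves are disjoint, Lott constructed particular solutions, in particular K\"ahler classes, which are biLipschitz close to a glued model and develop Eguchi-Hanson bubbles. He asked what happens for other initial metrics, classes and isotropy groups, in stronger topologies, and in higher dimensions.

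Our first result holds in every dimension. We write $g(t)$ for the Riemannian metric of $\omega(t)$ and $d_t$ for its distance.

\begin{theorem}\label{thmA}
Let $X$ be a smooth minimal model of general type and let $\omega(t)$ solve \eqref{krf}. There is a constant $C=C(X,\omega_0)$ such that for all $t\ge0$,
\begin{equation}\label{rate}
\dgh\big((X,d_t),(\Xc,\dke)\big)\le C(1+t)^{3/2}e^{-t/2}.
\end{equation}
In each dimension $n\ge2$ there are examples for which the left side is at least $ce^{-t/2}$ for all large $t$, with $c>0$.
\end{theorem}

For surfaces we find the exact order and describe the singularities. Each singular point $p\in\Xc$ is then modeled on $\mathbb C^2/\Gamma_p$ with $\Gamma_p\subset SU(2)$, and $D_p=\Phi^{-1}(p)$ is an $A$-$D$-$E$ configuration of $(-2)$-curves $D_j$. Let $M_p$ be the minimal resolution of $\mathbb C^2/\Gamma_p$, equipped with Kronheimer's Ricci-flat ALE K\"ahler metric \cite{Kr1} in which the curve corresponding to $D_j$ has area $\int_{D_j}\omega_0$.

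\begin{theorem}\label{thmB}
Let $X$ be a minimal surface of general type and let $\omega(t)$ solve \eqref{krf}. There are positive constants $C,c$, depending on $(X,\omega_0)$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item For all $x,y\in X$ and $t\ge0$,
$$|d_t(x,y)-\dke(\Phi(x),\Phi(y))|\le Ce^{-t/2}.$$
If $D\ne\emptyset$, then for all large $t$,
$$ce^{-t/2}\le\dgh\big((X,d_t),(\Xc,\dke)\big)\le Ce^{-t/2}.$$
\item $|\Ric|\le C$ and $|\Rm|\le Ce^t$ on $X\times[0,\infty)$.
\item Suppose $D\neq\emptyset$. If $t_i\to\infty$ and $x_i\in D_p$, then a subsequence of $(X,e^{t_i}g(t_i),x_i)$ converges to $M_p$ in the smooth pointed Cheeger-Gromov sense. Moreover,
$$\lim_{t\to\infty}e^{-t}\sup_X|\Rm(g(t))|=\max_p\,\sup_{M_p}|\Rm|.$$
\end{enumerate}
\end{theorem}

It was known that the curvature is unbounded when $D\ne\emptyset$ \cite{ToZ}. The Ricci bound cannot be improved to uniform convergence of $\Ric(\omega)+\omega$ to zero, because $\Ric(\omega)$ integrates to zero on each $D_j$. Part (iii) answers Lott's questions about surfaces at the level of blow-up limits; we do not construct a global model flow.

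On a surface of general type which is not minimal, the flow reaches the minimal model $X_{\min}$ after finitely many surgeries \cite{SW1}. Restarting it there and undoing the normalization, we obtain:

\begin{corollary}
On any surface of general type, every solution of $\partial_\tau\tilde\omega=-\Ric(\tilde\omega)$, continued through its surgeries, satisfies for all large $\tau$
$$|\Rm|\le C,\qquad|\Ric|\le C/\tau,\qquad \dgh\big((X_{\min},\tilde g(\tau)),(\Xc,\sqrt\tau\,\dke)\big)\le C.$$
\end{corollary}

For $n\ge3$ we expect that the factor $(1+t)^{3/2}$ in \eqref{rate} can be dropped, but we have not proved this. A factor $t^{1/2}$ is lost in Lemma \ref{local}, and a factor $t$ in Proposition \ref{dist}.

The proof rests on the estimate $|\partial_tg|\le Cte^{-t}r^{-2}$, where $r$ is the curvature radius. We combine it with the regularity theory of Bamler and Q.S. Zhang \cite{Ba,BZ} to find almost minimizing paths along which the metric hardly changes. For this we use the gradient inequality of Bakry and Ledoux \cite{BL} with a varying heat parameter, as in the space-time Wasserstein estimates of \cite{EKS,Ku}. The negative part of the Ricci curvature is treated as a Kato potential (cf.\ \cite{Ca}). On surfaces we control bubbles by their periods, an idea used in \cite{CLW}.

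\section{A priori estimates}

Our conventions are $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, $\Ric(\omega)=-\ddb\log\det(g_{i\bar j})$, $R=\tr_\omega\Ric(\omega)$ and $\Delta=\tr_\omega\ddb=\frac12\Delta_g$. Constants are \emph{uniform} if they depend only on $(X,\omega_0)$. The letters $C,c$ denote positive uniform constants. We write $B_t(x,\rho)$ for $g(t)$-balls and $\fint$ for averages.

Let $\chi=\frac1m\Phi^*\omega_{\mathrm{FS}}\in2\pi c_1(K_X)$, and let $\Omega$ be a smooth volume form with $\ddb\log\Omega=\chi$. Then $\omega=\chi+e^{-t}(\omega_0-\chi)+\ddb\varphi$, where
$$\dot\varphi=\log\frac{\omega^n}{\Omega}-\varphi,\qquad\varphi|_{t=0}=0.$$
Set
$$h=\Ric(\omega)+\omega=-\partial_t\omega,\qquad\eta=e^th,\qquad v=e^t\dot\varphi.$$
Differentiating in $t$ gives
\begin{equation}\label{eta}
\eta=\omega_0-\chi-\ddb v,\qquad\partial_tv=-\tr_\omega\eta.
\end{equation}
Thus $\eta$ is closed and $\partial_t\eta=\ddb\tr_\omega\eta$. Taking the trace, and using the Weitzenb\"ock formula, we get
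\begin{equation}\label{evol}
(\partial_t-\Delta)\tr_\omega\eta=e^{-t}|\eta|^2,\qquad(\partial_t-\Delta)|\eta|^2\le C(1+|\Rm|)|\eta|^2.
\end{equation}
The curvature radius is
$$r(x,t)=\sup\{\rho\in(0,1]:\ |\Rm(g(t))|\le\rho^{-2}\text{ on }B_t(x,\rho)\}.$$
It is continuous, and $1$-Lipschitz in $x$ with respect to $g(t)$.

We begin by collecting what we need from the literature.

\begin{lemma}\label{known}
Part (i) below holds for all $t\ge0$, and the other parts hold for all large $t$ and all $x\in X$.
\begin{enumerate}[label=(\roman*)]
\item $c\,\Omega\le\omega^n\le C\Omega$, $|R|\le C$ and $\chi\le C\omega$.
\item $\Vol B_t(x,\rho)\ge c\rho^{2n}$ for $\rho\le1$, the diameter is uniformly bounded, and $\|f\|_{2n/(n-1)}\le C(\|\nabla f\|_2+\|f\|_2)$ for all $f\in C^1(X)$. For $0<\tau\le1$, the heat kernel of the fixed metric $g(t)$ is at most $C\tau^{-n}\exp(-d_t(x,y)^2/C\tau)$.
\item For $0\le q<4$ and $\rho>0$,
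$$\int_{B_t(x,\rho)}r(\cdot,t)^{-q}\,\omega^n\le C_q\,\rho^{2n-q}.$$
If $n=2$, then also $\int_X|\Rm|^2\omega^2\le C$ and $\Vol\{r(\cdot,t)\le\rho\}\le C\rho^4$.
\item There is a uniform $\theta>0$ with the following property. Put $r=r(x,t)$. There is a holomorphic chart $z$ centered at $x$, onto $\{|z|<3\}$, in which the metrics $r^{-2}g(t+r^2\tau)$, $-\theta\le\tau\le0$, are uniformly equivalent to the Euclidean metric and uniformly bounded in each $C^k$ norm in $(z,\tau)$. Writing $N_j=\{|z|<j\}$, we have $B_t(x,\theta r)\subset N_{1/2}$.
\item There is a uniform $\ve\in(0,1)$ such that if $\rho\le\ve$ and $\Vol B_t(x,\rho)$ is at least $1-\ve$ times the volume of a Euclidean $\rho$-ball, then $r(x,t)\ge\ve\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is in \cite{TZo,Zz}; see also \cite{ST2}. The other parts depend on a lower bound for Perelman's entropy $\mu$, which we recall how to obtain.

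By (i) and \cite[Theorem 2.1]{GPSS}, a uniform Sobolev inequality $\|f\|_{2\beta}\le C(\|\nabla f\|_2+\|f\|_2)$ holds for some $\beta>1$. Jensen's inequality then gives
$$\int f^2\log f^2\le C+C\log(1+\|\nabla f\|_2^2)\quad\text{when }\|f\|_2=1.$$
Since $R$ is bounded, $\mu(g(t),\tau)$ is uniformly bounded below for $\tau$ in any compact subset of $(0,\infty)$. Now $e^tg(t)$ is a Ricci flow in the time variable $e^t/2$, so Perelman's monotonicity \cite{P} gives
$$\mu(g(t),\tau)\ge\mu\big(g(t-1),\,e\tau+\tfrac{e-1}2\big).$$
Hence for $t\geq1$ the lower bound holds for $\tau$ in any bounded interval $(0,\tau_0]$.

The volume lower bound in (ii) is now Perelman's, and it bounds the diameter because the total volume is bounded. The Sobolev and heat kernel bounds follow from the logarithmic Sobolev inequalities expressed by the entropy bound \cite[Chapters 2 and 3]{Da}.

After rescaling, the flow on $[t-1,t]$ is a Ricci flow with uniform bounds on scalar curvature and entropy. The first estimate in (iii) is \cite[Theorem 1.7]{Ba}, together with the volume upper bound of \cite{Zq} and a covering argument for large $\rho$. The statements for $n=2$ are \cite[Theorem 1.8]{BZ}. Part (iv) follows from backward pseudolocality \cite[Theorem 1.5]{BZ}, Shi's estimates, noncollapsing, and the holomorphic charts of \cite[Proposition 1.2]{TY}. Part (v) is the $\ve$-regularity theorem of \cite[Section 5]{Ba}, applied after rescaling by $\rho^{-2}$. Its a priori integral hypothesis on the curvature radius is supplied by (iii).
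\end{proof}

By Kodaira's lemma there is an effective divisor $Z$ such that a multiple of $K_X$, minus $Z$, is ample. Let $\psi\le0$ be a large multiple of $\log|s_Z|^2$, where $s_Z$ is a defining section measured in a suitable Hermitian metric. Then for some $A\ge1$ and $\alpha>0$,
\begin{equation}\label{psi}
A\chi+\ddb\psi\ge\omega_0\ \text{ as currents},\qquad\int_Xe^{-\alpha\psi}\,\Omega<\infty.
\end{equation}
The next lemma uses $\psi$ as a barrier, following Tsuji \cite{Ts}.

\begin{lemma}\label{vbound}
On $X\times[0,\infty)$ we have $\psi-C(1+t)\le v\le C(1+t)$.
\end{lemma}

\begin{proof}
By \eqref{eta}, $(\partial_t-\Delta)v=\tr_\omega\chi-\tr_\omega\omega_0\le C$, which gives the upper bound. Away from $Z$,
$$(\partial_t-\Delta)(v-\psi)\ge-(A-1)\tr_\omega\chi\ge-C.$$
Since $v-\psi\to+\infty$ along $Z$, the minimum principle gives the lower bound.
\end{proof}

From now on $t$ is assumed to be sufficiently large.

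\begin{lemma}\label{local}
Fix $(x,t)$, put $r=r(x,t)$, and take the chart of Lemma \ref{known}(iv). There is a smooth function $w$ on $N_1\times[0,\infty)$ such that for all $s\ge0$,
$$\ddb w(s)=\eta(s),\qquad\partial_sw=\tr_{\omega(s)}\ddb w,$$
and
$$\fint_{N_1}|w(s)|\,\omega(t)^n\le C\big(1+s+\log r^{-1}\big).$$
\end{lemma}

\begin{proof}
The volume of $N_3$ is comparable to $r^{2n}$, and $\omega^n\le C\Omega$. By Jensen's inequality and \eqref{psi},
\begin{equation}\label{jensen}
\fint_{N_3}|\psi|\,\omega(t)^n\le\frac1\alpha\log\fint_{N_3}e^{-\alpha\psi}\omega(t)^n\le C(1+\log r^{-1}).
\end{equation}
Pair the first inequality in \eqref{psi} with $\zeta\,\omega(t)^{n-1}$, where $\zeta$ is a fixed cutoff function of $z$, supported in $N_3$ and equal to $1$ on $N_2$. Since $|\Delta\zeta|\le Cr^{-2}$, this gives
$$r^2\fint_{N_2}\tr_{\omega(t)}\omega_0\ \omega(t)^n\le C(1+\log r^{-1}).$$
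So the coefficients of $\omega_0-\chi$ in the coordinates $z$ have Lebesgue $L^1(N_2)$ norm at most $C(1+\log r^{-1})$.

It follows that $\omega_0-\chi=\ddb f_0$ on $N_1$, for a smooth $f_0$ whose Lebesgue $L^1(N_1)$ norm satisfies the same bound. Indeed, first subtract $\ddb$ of the Newtonian potential of the Euclidean trace of $\omega_0-\chi$, cut off near $\partial N_2$. On a smaller ball the remainder is closed and trace-free, so its coefficients are harmonic and their $C^k$ norms are controlled by the $L^1$ bound. The local $\partial\overline\partial$-lemma then applies to the remainder.

Set $w=f_0-v$. The two equations follow from \eqref{eta}, and the bound follows from Lemma \ref{vbound} and \eqref{jensen}.
\end{proof}

We can now estimate the velocity of the flow. Write
$$\delta=\delta(t)=te^{-t}.$$

\begin{proposition}\label{pointwise}
At each point, $|h|\le C\min\{\delta r^{-2},\,r^{-1}\}$, where $r=r(x,t)$.
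\end{proposition}

\begin{proof}
We work in the cylinder of Lemma \ref{known}(iv), where $|\Rm|\le Cr^{-2}$. The second formula in \eqref{evol} and the parabolic mean value inequality give
\begin{equation}\label{mv}
|h|^2(x,t)\le Cr^{-2n-2}\int_{t-\theta r^2}^t\int_{N_1}|h|^2\,\omega^n\,ds.
\end{equation}
The first formula in \eqref{evol} can be written as
$$(\partial_t-\Delta)(R+n)=|h|^2-(R+n).$$
Multiply by a cutoff function of $z$ and integrate. Since $|R|\le C$, the double integral in \eqref{mv} is at most $Cr^{2n}$. Hence $|h|\le Cr^{-1}$, as in \cite{BZ}. If $r\le e^{-t}$, this also implies $|h|\le C\delta r^{-2}$.

If $r>e^{-t}$, the function $w$ of Lemma \ref{local} solves a uniformly parabolic linear equation in the variables $(z,\tau)$. Its $L^1$ norm on each time slice of the cylinder is at most $Ct$. Interior estimates bound its second derivatives at the center by $Ct$. Thus $|\eta|(x,t)\le Ctr^{-2}$, as required.
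\end{proof}

To integrate this estimate in time, we must prevent regions of high curvature from moving onto a given point.

\begin{proposition}\label{persist}
There are uniform constants $K,C_1$ and $c_1\in(0,1)$ such that if $r_0=r(x,t)\ge K\sqrt{\delta(t)}$, then for every $s\ge t-1$,
$$r(x,s)\ge c_1r_0,\qquad|g(s)-g(t)|_{g(t)}(x)\le C_1\,\delta(t)\,r_0^{-2}.$$
\end{proposition}

\begin{proof}
Write $\delta=\delta(t)$ and $\kappa_s=|g(s)-g(t)|_{g(t)}$. We denote by $\Psi$ any quantity tending to zero as $K\to\infty$, uniformly in $x,t,s$. Note that $\int_{t-1}^\infty\delta(s)\,ds=e\delta$.

We first estimate $\kappa_s$ on average. Take $w$ from Lemma \ref{local} and set $W(s)=-\int_t^se^{-\sigma}w(\sigma)\,d\sigma$. Since $\log r_0^{-1}\le t$, we have
$$\fint_{N_1}(|W(s)|+|\dot W(s)|)\,\omega(t)^n\le C\delta\qquad\text{for }s\ge t-1.$$
Integrating $\partial_s\omega=-e^{-s}\ddb w$ and $\partial_s\log\omega^n=-e^{-s}\partial_sw$ gives
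$$\omega(s)=\omega(t)+\ddb W(s),\qquad\log\frac{\omega(s)^n}{\omega(t)^n}=\dot W(s)-\dot W(t)+W(s).$$
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $\omega(s)$ with respect to $\omega(t)$, then
$$0\le\sum_j(\lambda_j-1-\log\lambda_j)=\tr_{\omega(t)}\ddb W(s)-\dot W(s)+\dot W(t)-W(s).$$
Integration against a cutoff function shows that the average of this quantity over $N_{1/2}$ is at most $C\delta r_0^{-2}\le CK^{-2}$. For each $\beta>0$ we have $|\lambda-1|\le\beta+C_\beta(\lambda-1-\log\lambda)$ for all $\lambda>0$. Therefore
\begin{equation}\label{L1}
\fint_{N_{1/2}}\kappa_s\,\omega(t)^n\le\Psi\qquad\text{for all }s\ge t-1.
\end{equation}

Let $\ve$ be as in Lemma \ref{known}(v). Choose $\rho=\theta_1r_0$, with $\theta_1\le\min\{\theta,\ve\}$ uniform and so small that the $g(t)$-exponential map at $x$ is a diffeomorphism on the $\rho$-ball, with Jacobian between $1-\ve/2$ and $2$. Put $b=\ve\rho/2$. Let $I$ be the largest interval in $[t-1,\infty)$ which contains $t$ and on which $r(x,s)\ge b$.

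Consider $B'=B_t(x,b/8)$. As long as $s\in I$ and $\frac12g(t)\le g(s)\le2g(t)$ on $B'$, we have $B'\subset B_s(x,b/4)$, and so $r(\cdot,s)\ge b/2$ on $B'$. Proposition \ref{pointwise} then gives $|\partial_sg|\le C\delta(s)b^{-2}$ on $B'$. For large $K$, integration and a continuity argument yield
\begin{equation}\label{inner}
\kappa_s\le C\delta r_0^{-2}\le CK^{-2}\qquad\text{on }B'\times I.
\end{equation}

Now fix $s\in I$, and consider the radial $g(t)$-geodesics of length $\rho$ from $x$. The integral of $\kappa_s$ along such a geodesic, averaged over all directions, is at most $\Psi\rho$. Inside $B'$ this follows from \eqref{inner}. Outside $B'$ it follows from \eqref{L1}, because there the volume density in polar coordinates is at least $c\rho^{2n-1}$.

A $g(t)$-unit vector has $g(s)$-length at most $1+\kappa_s$. By Markov's inequality, $B_s(x,\rho)$ therefore contains all of $B_t(x,\rho)$ except for a set of $g(t)$-volume at most $\Psi\rho^{2n}$. Also $\omega(s)^n\ge(1-C\kappa_s)\omega(t)^n$. Using \eqref{L1} once more, we see that the $g(s)$-volume of $B_s(x,\rho)$ is at least $1-\ve/2-\Psi$ times that of a Euclidean $\rho$-ball.

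For large $K$, Lemma \ref{known}(v) gives $r(x,s)\ge2b$ for all $s\in I$. By continuity $I=[t-1,\infty)$, and \eqref{inner} completes the proof.
\end{proof}

\section{Gromov-Hausdorff convergence}

Fix a large time $t$. In this section $g=g(t)$, $r=r(\cdot,t)$, and $P_\tau=e^{\tau\Delta_g}$ is the heat semigroup of this fixed metric. Set
$$a=a(t)=t\sqrt\delta=t^{3/2}e^{-t/2}.$$

\begin{lemma}\label{heat}
For $0\le q<4$ and $0<\tau\le1$, we have
$$P_\tau(r^{-q})(x)\le C_q\big(\sqrt\tau+r(x)\big)^{-q}.$$
\end{lemma}

\begin{proof}
Decompose $X$ into $B_t(x,\sqrt\tau)$ and dyadic annuli about it. By Lemma \ref{known}(ii) and (iii), the contribution to $P_\tau(r^{-q})(x)$ from the complement of $B_t(x,\rho)$ is at most $C_q\tau^{-q/2}e^{-\rho^2/C\tau}$, for any $\rho\ge0$. Taking $\rho=0$ gives the bound $C_q\tau^{-q/2}$. Taking $\rho=r(x)/2$, and using $r\ge r(x)/2$ on $B_t(x,\rho)$, gives the bound $C_qr(x)^{-q}$.
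\end{proof}

The following is the main distance estimate.

\begin{proposition}\label{dist}
If $r(x,t)\ge a(t)$ and $r(y,t)\ge a(t)$, then
$$d_s(x,y)\le d_t(x,y)+Ca(t)\qquad\text{for all }s\ge t-1.$$
\end{proposition}

\begin{proof}
We introduce a conformal metric which penalizes high curvature. For a constant $L\ge1$ to be chosen, define
$$E=\min\{L,\ C_1\delta r^{-2}+a^3r^{-3}\},\qquad\bar g=(1+E)g,$$
and let $\bar d$ be the distance of $\bar g$. Write $\ell=d_t(x,y)$. We claim that there is a uniform constant $C_2$, \emph{independent of $L$}, such that for $t\ge T(L)$,
\begin{equation}\label{claim}
\bar d(x,y)\le\ell+C_2a.
\end{equation}
All constants $C$ in the proof of this claim are independent of $L$.

Let $f=\bar d(x,\cdot)$, so that $|\nabla f|^2\le1+E$ almost everywhere, and let $U_\tau=P_\tau f$. We only use times
$$0<\tau\le\tau_*:=C_3(a^{5/4}+\sqrt\delta),$$
where $C_3$ depends on the diameter bound. Note that $\tau_*/a\to0$ as $t\to\infty$. Let $m_*$ be the supremum of $|\nabla U_\tau|^2$ over $X\times(0,\tau_*]$, which is finite since $f$ is Lipschitz.

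We have $\Ric(g)\ge-(1+|h|)g$. Bochner's formula and Duhamel's principle give
$$|\nabla U_\tau|^2+2\int_0^\tau P_{\tau-\sigma}|\nabla^2U_\sigma|^2d\sigma\le1+P_\tau E+2m_*\int_0^\tau\big(1+\sup_XP_\sigma|h|\big)\,d\sigma.$$
The geometric mean of the two bounds in Proposition \ref{pointwise} is $|h|\le C\sqrt\delta\,r^{-3/2}$. By Lemma \ref{heat}, $P_\sigma|h|\le C\sqrt\delta\,\sigma^{-3/4}$. So the last term above is at most $Cm_*(\tau_*+\sqrt\delta)$. For large $t$ this first implies $m_*\le2(1+L)$. It then implies that the last term is at most $a$, provided $t\ge T(L)$.

Since $\Delta_gU_\tau=P_{\tau-\sigma}\Delta_gU_\sigma$, Jensen's inequality gives $(\Delta_gU_\tau)^2\le2nP_{\tau-\sigma}|\nabla^2U_\sigma|^2$. We conclude that
\begin{equation}\label{BL}
|\nabla U_\tau|^2+\frac\tau n(\partial_\tau U_\tau)^2\le1+a+P_\tau E\le1+a+C\Big(\frac\delta\tau+\frac{a^3}{\tau^{3/2}}\Big).
\end{equation}

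At $x$ and $y$ we have $r\ge a$, so Lemma \ref{heat} gives $P_\tau E\le C$ at these points. The first inequality in \eqref{BL} shows that $|\partial_\tau U_\tau|\le C\tau^{-1/2}$ there. Hence
\begin{equation}\label{ends}
|U_{a^2}(x)-f(x)|+|U_{a^2}(y)-f(y)|\le Ca.
\end{equation}

Let $\gamma:[0,\ell]\to X$ be a unit speed minimizing $g$-geodesic from $x$ to $y$. For $\xi\in[0,\ell]$, put $u=\min\{\xi,\ell-\xi\}$ and
$$\tau(\xi)=a^2(1+u/a)^{3/4}+\sqrt\delta\,u.$$
Then $\tau(0)=\tau(\ell)=a^2$ and $\tau(\xi)\le\tau_*$. By the inequality of arithmetic and geometric means and \eqref{BL},
\begin{align*}
\Big|\frac d{d\xi}U_{\tau(\xi)}(\gamma(\xi))\Big|
&\le\frac12\Big(|\nabla U_\tau|^2+\frac\tau n(\partial_\tau U_\tau)^2\Big)+\frac12\Big(1+\frac{n(\tau')^2}\tau\Big)\\
&\le1+a+C\Big(\frac\delta\tau+\frac{a^3}{\tau^{3/2}}+\frac{(\tau')^2}\tau\Big)\\
&\le1+a+C\Big(\frac{\delta}{a^2+\sqrt\delta\,u}+(1+u/a)^{-9/8}\Big).
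\end{align*}
In the last line we used $(\tau')^2/\tau\le2(1+u/a)^{-5/4}+2\delta/\tau$. Since $\ell\le C$, the integral of the last line over $[0,\ell]$ is at most
$$\ell+Ca+C\sqrt\delta\,\log\big(1+\ell\sqrt\delta/a^2\big)\le\ell+Ca+Ct\sqrt\delta\le\ell+Ca.$$
Together with \eqref{ends}, this proves \eqref{claim}.

Now let $\bar\gamma$ be a $\bar g$-minimizing curve from $x$ to $y$, and put $b=\frac12L^{-1/3}a$. Suppose that $\bar\gamma$ meets $\{r\le b\}$. Since $r(x)\ge2b$ and $r$ is $1$-Lipschitz, $\bar\gamma$ has a subarc of $g$-length at least $b$ on which $r\le2b$. On this subarc $E=L$. Therefore
$$\bar d(x,y)\ge\ell+\tfrac12L^{-1/3}(\sqrt{1+L}-1)\,a.$$
Fix $L$ so large that this contradicts \eqref{claim}. Then $r>b$ along $\bar\gamma$.

We have $b/\sqrt\delta=\frac12L^{-1/3}t\to\infty$. So for large $t$, Proposition \ref{persist} applies at every point of $\bar\gamma$, and $C_1\delta r^{-2}\le1\le L$ there. It follows that
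$$g(s)\le(1+C_1\delta r^{-2})g\le\bar g\quad\text{along }\bar\gamma,\text{ for all }s\ge t-1.$$
Hence $d_s(x,y)\le\bar d(x,y)\le\ell+C_2a$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thmA}]
For small $\lambda>0$, the set $\{r(\cdot,t)\ge\lambda\}$ is $C\lambda$-dense in $(X,d_t)$. Indeed, if it misses $B_t(x,\rho)$ with $\rho\le1$, then Lemma \ref{known}(ii), and (iii) with $q=1$, give $c\rho^{2n}/\lambda\le C\rho^{2n-1}$.

Let $t$ be large, so that $a(t+1)\le a(t)$, and define
$$G=\{r(\cdot,t)\ge c_1^{-1}a(t)\}.$$
Applying Proposition \ref{persist} at the times $t+1$ and $t$, we find
$$\{r(\cdot,t+1)\ge c_1^{-2}a(t)\}\subset G\subset\{r(\cdot,t+1)\ge a(t)\}.$$
Thus $G$ is $Ca(t)$-dense for both $d_t$ and $d_{t+1}$. Proposition \ref{dist}, applied at both times, gives $|d_t-d_{t+1}|\le Ca(t)$ on $G\times G$. Therefore
$$\dgh\big((X,d_t),(X,d_{t+1})\big)\le Ca(t).$$
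The spaces $(X,d_{t+k})$ converge to $(\Xc,\dke)$ as $k\to\infty$ by \cite{Wa,LTZ}, and $\sum_{k\ge0}a(t+k)\le Ca(t)$. This proves \eqref{rate} for large $t$. For bounded $t$ it is trivial.
\end{proof}

\section{Complex surfaces}

We now take $n=2$. Each $p\in\Xc$ has a neighborhood whose preimage $U_p\subset X$ retracts onto $D_p=\Phi^{-1}(p)$ and carries a nowhere vanishing holomorphic $2$-form $\Theta_p$ (see \cite{BHPV}). Shrinking $U_p$ and using Lemma \ref{known}(i), we may assume that
$$c\le|\Theta_p|_{g(t)}\le C\quad\text{on }U_p.$$
The lattice $\Lambda_p=H_2(U_p;\mathbb Z)$ is zero if $p$ is a smooth point. Otherwise it is the negative definite root lattice with basis the curves $D_j\subset D_p$. Each class of square $-2$ then has the form $\pm\sum m_jD_j$, with nonnegative integers $m_j$. Since $K_X\cdot D_j=0$,
\begin{equation}\label{area}
\int_{D_j}\omega(t)=e^{-t}\int_{D_j}\omega_0.
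\end{equation}

We use Kronheimer's classification \cite{Kr1,Kr2} in the following form. A nonflat ALE hyperk\"ahler $4$-manifold $M$ is diffeomorphic to the minimal resolution of $\mathbb C^2/\Gamma$ for a nontrivial finite $\Gamma\subset SU(2)$. In particular, $H_2(M;\mathbb Z)$ is a nonzero negative definite root lattice. This lattice and the periods of the three K\"ahler forms determine $M$ up to isometry.

\begin{lemma}\label{blowup}
Let $t_i\to\infty$, $Q_i\to\infty$ and $x_i\in X$. Suppose that $\sup_X|\Rm(g(t_i))|\le CQ_i$ and $\Phi(x_i)\to p$. Then a subsequence of $(X,Q_i\omega(t_i),x_i)$ converges smoothly to an ALE hyperk\"ahler surface $(M,\omega_\infty)$, possibly flat $\mathbb C^2$. The forms $Q_i\Theta_p$ converge to a nonzero parallel form $\Theta_\infty$. For large $i$, the Cheeger-Gromov embeddings $F_i$ induce injections $H_2(M;\mathbb Z)\to\Lambda_p$ which preserve the intersection form.
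\end{lemma}

\begin{proof}
We have $r(\cdot,t_i)\ge cQ_i^{-1/2}$, so Lemma \ref{known}(iv) gives a smooth complete K\"ahler limit. It is Ricci-flat because $|h|\le Cr^{-1}\le CQ_i^{1/2}$. By Lemma \ref{known}(ii) and (iii), it has Euclidean volume growth and square integrable curvature. Hence it is ALE by \cite{BKN} (cf.\ \cite[Corollary 1.9]{BZ}).

Since $\chi\le C\omega$, the maps $\Phi\circ F_i$ converge to $p$ on compact sets. So $F_i$ maps any given compact subset of $M$ into $U_p$ for large $i$. The norms of $Q_i\Theta_p$ in the rescaled metrics are bounded above and away from zero, so these forms subconverge to a holomorphic form $\Theta_\infty$ with the same bounds. As $M$ is Ricci-flat, $\log|\Theta_\infty|$ is harmonic. It is bounded, hence constant by Yau's Liouville theorem. Bochner's formula shows that $\Theta_\infty$ is parallel, so $M$ is hyperk\"ahler.

Finally, $M$ retracts onto a compact domain, on which $F_i$ is an orientation preserving embedding into $U_p$. The induced map on $H_2$ preserves the intersection form. It is injective because this form is definite.
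\end{proof}

\begin{proposition}\label{curv}
We have $|\Rm|\le Ce^t$, and part (iii) of Theorem \ref{thmB} holds.
\end{proposition}

\begin{proof}
Suppose that $Q_i=\sup_X|\Rm(g(t_i))|$ satisfies $Q_ie^{-t_i}\to\infty$. Apply Lemma \ref{blowup} at points where the supremum is attained. The limit is not flat, so it contains a cycle $\Sigma$ of square $-2$. The class of $F_i(\Sigma)$ is $\pm\sum m_jD_j\ne0$, with $m_j\ge0$. By \eqref{area},
$$\Big|\int_\Sigma F_i^*\big(Q_i\omega(t_i)\big)\Big|\ge cQ_ie^{-t_i}\to\infty.$$
But the left side converges to $|\int_\Sigma\omega_\infty|$. This contradiction proves $|\Rm|\le Ce^t$.

We may now apply Lemma \ref{blowup} with $Q_i=e^{t_i}$ and $x_i\in D_p$, where $p$ is singular. The metrics $e^{t_i}g(t_i)$ have bounded geometry, so a holomorphic curve has area at least $c$ in each unit ball centered on it. By \eqref{area}, the connected curve $D_p$ has bounded area in these metrics, and hence bounded diameter. It therefore lies in the image under $F_i$ of a fixed compact set. Consequently $H_2(M;\mathbb Z)\to\Lambda_p$ is onto, and so is an isometry of lattices.

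There are only finitely many classes of square $-2$ in $H_2(M;\mathbb Z)$. Passing to a subsequence, we may assume that the classes $\Sigma_j$ corresponding to $D_j$ do not depend on $i$. Then
$$\int_{\Sigma_j}\omega_\infty=\int_{D_j}\omega_0,\qquad\int_{\Sigma_j}\Theta_\infty=\lim_ie^{t_i}\int_{D_j}\Theta_p=0.$$
These are the periods of $M_p$, so $M$ is isometric to $M_p$. In particular,
$$\liminf_{t\to\infty}e^{-t}\sup_X|\Rm|\ge\max_p\sup_{M_p}|\Rm|>0.$$

For the reverse inequality, take any $t_i\to\infty$. Apply Lemma \ref{blowup} with $Q_i=e^{t_i}$ at maximum points $x_i$ of $|\Rm|$, passing to a subsequence so that $\Phi(x_i)\to p$. The limit is not flat, so it contains a cycle $\Sigma$ with $F_i(\Sigma)$ nonzero in $\Lambda_p$. Since $\Lambda_p$ is nondegenerate, $F_i(\Sigma)$ meets some $D_j$. Thus $x_i$ lies at bounded rescaled distance from $D_p$, and the limit is again $M_p$. This gives the required bound for the upper limit.
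\end{proof}

In particular, $r\ge ce^{-t/2}$. We use this to remove the factor $t$ from Proposition \ref{pointwise}.

\begin{proposition}\label{ricci}
We have $|h|\le Ce^{-t}r^{-2}\le C$.
\end{proposition}

\begin{proof}
Let $S=\tr_\omega\eta$. On a surface, $|\eta|^2\omega^2=S^2\omega^2-2\eta\wedge\eta$. The class of $\eta$ is independent of $t$, so
\begin{equation}\label{hodge}
\|\eta\|_2^2\le C\|S\|_2^2+C.
\end{equation}
By \eqref{evol} and the minimum principle, $S\ge-C$. Also $\int S\omega^2=2\int\eta\wedge\omega$ is bounded. Hence $\|S\|_1\le C$. The Sobolev inequality and the interpolation $\|S\|_2\le\|S\|_1^{1/3}\|S\|_4^{2/3}$ now give
\begin{equation}\label{nash}
\|S\|_2+\|S\|_4\le C(1+\|\nabla S\|_2).
\end{equation}

Since $\Vol\{r\le\rho\}\le C\rho^4$ and $r\ge ce^{-t/2}$, we have $\int r^{-16/3}\omega^2\le Ce^{2t/3}$. Proposition \ref{pointwise} therefore implies $\|\eta\|_{8/3}^2\le Ct^2e^{t/2}$. Using \eqref{evol}, $\partial_t\omega^2=-e^{-t}S\omega^2$, and norms taken with respect to $\omega^2$, we compute
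\begin{align*}
\frac d{dt}\|S\|_2^2&=-\|\nabla S\|_2^2+e^{-t}\int_X(2S|\eta|^2-S^3)\,\omega^2\\
&\le-\|\nabla S\|_2^2+Ce^{-t}\|S\|_4\|\eta\|_{8/3}^2\\
&\le-\|\nabla S\|_2^2+C\|S\|_4\ \le\ -c\|S\|_2^2+C,
\end{align*}
where the last step uses \eqref{nash}. So $\|S\|_2\le C$, and \eqref{hodge} gives $\|h\|_2\le Ce^{-t}$. Substituting this in \eqref{mv}, we obtain $|h|^2\le Ce^{-2t}r^{-4}$.
\end{proof}

We can now finish the proofs of both theorems.

\begin{proof}[Proof of Theorem \ref{thmB}]
Parts (ii) and (iii) are contained in Propositions \ref{curv} and \ref{ricci}. It remains to prove (i).

For $\rho\le1$, take a maximal $\rho$-separated subset of $\{r(\cdot,t)\le\rho\}$. The balls of radius $\rho/2$ about its points are disjoint and lie in $\{r\le2\rho\}$. By Lemma \ref{known}(ii) and (iii), there are at most $C$ of them. Thus $\{r\le\rho\}$ is covered by at most $C$ balls of radius $\rho$, and any minimizing geodesic $\gamma$ meets it in a set of length at most $C\rho$. Summing over dyadic $\rho\ge ce^{-t/2}$ and using Proposition \ref{ricci}, we get
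$$\int_\gamma|h|\le Ce^{-t}\int_\gamma r^{-2}\le Ce^{-t/2}.$$
The function $t\mapsto d_t(x,y)$ is locally Lipschitz. Where it is differentiable, its derivative equals that of the length of a minimizing geodesic. Hence $|\partial_td_t(x,y)|\le Ce^{-t/2}$ for almost every $t$, and $d_t$ converges to a continuous pseudometric $d_\infty$ with
$$|d_t-d_\infty|\le Ce^{-t/2}.$$

Smooth convergence away from $D$ shows that $d_\infty\le\Phi^*\dke$ on $X\setminus D$, and by continuity this holds on $X$. So the metric quotient of $(X,d_\infty)$ is the image of $(\Xc,\dke)$ under a $1$-Lipschitz surjection. This quotient is also the Gromov-Hausdorff limit of the flow, so it is isometric to $(\Xc,\dke)$ by \cite{GSW}. A $1$-Lipschitz surjection of a compact metric space onto itself is an isometry. Therefore $d_\infty=\Phi^*\dke$, which proves both upper bounds in (i).

For the lower bound, suppose that $D\ne\emptyset$ and that the Gromov-Hausdorff distance is $o(e^{-t_i/2})$ along some sequence $t_i\to\infty$. By (iii), $M_p$ is then a pointed Gromov-Hausdorff limit of the spaces $(\Xc,e^{t_i/2}\dke)$, for suitable base points. Every such limit of rescalings of a compact Riemannian orbifold is a quotient of Euclidean space by a finite group. Since $M_p$ is not flat, this is impossible.
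\end{proof}

\begin{proof}[Proof of the optimality in Theorem \ref{thmA}]
Let $X=X'\times Y$, where $X'$ is a minimal surface of general type containing a $(-2)$-curve, and $Y$ is a product of $n-2$ curves of genus at least two. Take a product initial metric whose second factor is K\"ahler-Einstein with $\Ric=-\omega$. The flow is then a product, and it converges to the orbifold $X'_{\mathrm{can}}\times Y$. Its rescalings by $e^t$, based at points of $D_p\times Y$, subconverge to the nonflat space $M_p\times\mathbb C^{n-2}$. The last paragraph of the preceding proof now gives the lower bound $ce^{-t/2}$.
\end{proof}

\end{document}
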